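\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\wT}{\widetilde T}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Embeddings of Schatten classes in optimal dimension]{Embeddings of Schatten classes into noncommutative symmetric spaces of optimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a noncommutative Johnson--Schechtman theorem: for $0<q<p<2$ and $\varepsilon>0$, the Schatten class $S_p^n$ is $(1+\varepsilon)$-isomorphic to a subspace of $S_q^m$ as soon as $m\ge K(p,q,\varepsilon)n$. The order of $m$ is optimal, and the result extends to symmetric spaces whose separable part contains $t^{-1/p}$. For $1<q<p<2$ and all $m\ge n$, we also determine the least distortion of an embedding of $S_p^n$ into $S_q^m$, up to constants depending only on $p$ and $q$.
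\end{abstract}

\maketitle

\section{Introduction}

Stable random variables place $L_p(0,1)$ isometrically inside $L_q(0,1)$ when $q<p<2$ \cite{BDK}. More generally, they place it inside every symmetric function space containing
$$w_p(t):=t^{-1/p},\qquad 0<t<1,$$
see \cite{JMST}. In finite dimensions one has to ask how much room such an embedding needs. Write $\dis(X,Y)$ for the infimum of $\|T\|\|T^{-1}\|$ over injective linear maps $T:X\to Y$, where $T^{-1}$ is defined on $T(X)$. The following answer is due to Johnson and Schechtman \cite{JS82} (see also \cite{Pi}, and \cite{BLM} for $q>1$).

\begin{thm}\label{JS}
Let $0<q<p<2$ and $\varepsilon>0$. There is $K=K(p,q,\varepsilon)$ such that $\dis(\ell_p^n,\ell_q^m)\le1+\varepsilon$ whenever $m\ge Kn$.
\end{thm}

Isomorphic versions with $m=(1+\eta)n$ were studied in \cite{NZ} and established in \cite{JS03,FG}.

The infinite-dimensional results now have noncommutative counterparts. Junge \cite{Ju} embedded $L_p(\mathcal M)$ isometrically into a noncommutative $L_q$-space for semifinite $\mathcal M$. Huang, Junge, Sukochev and Zanin \cite{HJSZ} recently showed that, for any von Neumann algebra $\mathcal M$ on a separable Hilbert space, there is a noncommutative probability space $(\mathcal N,\sigma)$ such that $L_p(\mathcal M)$ embeds isometrically into $E(\mathcal N,\sigma)$ whenever $w_p\in E$.

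Junge's theorem gives $\dis(S_p^n,S_q^m)\le1+\varepsilon$ for some $m$. However, the algebras used in these works are very large. The Kruglov operator \cite{JSZ} of a matrix algebra, for instance, takes values in the direct sum of all its tensor powers. The sampling arguments that reduce dimension in $L_q$ have no known matrix analogue \cite{NPS}, and finite subsets of $S_1$ can require exponentially large matrices at distortion very close to $1$ \cite{RV}. Exact isometries $S_p^n\to S_q^m$ do not exist for $n\ge2$ and $1\le q<p<2$ \cite{CHPPR}. This leaves the following problem.
\begin{quote}
\emph{How large must $m$ be for $S_q^m$ to contain a good copy of $S_p^n$?}
\end{quote}
For $p=2$ it concerns Euclidean sections, and the answer is classical \cite{FLM,ST}. For $p<2$ we know of no earlier polynomial bound on $m$, even at a large fixed distortion. Comparing dimensions gives $m\ge n$. Our main result shows that this trivial bound has the right order, and it is a finite-dimensional form of the theorem of \cite{HJSZ}. Below, $E(\M_m)$ is formed with the normalized trace.

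\begin{thm}\label{main}
Let $0<p<2$, and let $E$ be a symmetric quasi-Banach function space on $(0,1)$ containing $w_p$.
\begin{enumerate}
\item[(i)] Suppose that the quasi-norm of $E$ is continuous and $\|w_p\chi_{(0,s)}\|_E\to0$ as $s\to0$. For every $\varepsilon>0$ there is $K=K(p,E,\varepsilon)$ such that
$$\dis(S_p^n,E(\M_m))\le1+\varepsilon\quad\text{whenever } m\ge Kn.$$
\item[(ii)] For every $\eta>0$ there is $D=D(p,E,\eta)$ such that
$$\dis(S_p^n,E(\M_m))\le D\quad\text{whenever } m\ge(1+\eta)n.$$
\end{enumerate}
In particular, both assertions hold with $S_q^m$ in place of $E(\M_m)$, for $0<q<p$.
\end{thm}

In the reflexive range we determine the distortion for every pair of sizes.

\begin{thm}\label{sharp}
Let $1<q<p<2$ and $m\ge n$. Then, with constants depending only on $p$ and $q$,
$$\dis(S_p^n,S_q^m)\asymp L^{\frac1q-\frac1p},\qquad L:=\min\Big\{n,\Big(\frac m{m-n}\Big)^{\frac q{2-q}}\Big\},$$
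where $L=n$ if $m=n$. For $q=1$ the lower estimate is unchanged, and the upper estimate holds with an additional factor $\log^2(2L)$.
\end{thm}

The embeddings come from the random map $x\mapsto\sum_jj^{-1/p}G_jxH_j^*$, where $G_j,H_j$ are Gaussian matrices. The weights are those of Pisier's proof \cite{Pi} of Theorem \ref{JS}. For a single $x$, related sums of rank-one matrices are known models of freely infinitely divisible laws \cite{BG}. The difficulty is to control all $x$ at once.

We do this in two steps. First, after a part of small rank is removed, the singular value distribution of the image concentrates at speed $m^2$. This matches the entropy of $S_p^n$, but it does not control the largest singular values well enough. Second, we correct these by a two-sided change of density. This is a matrix analogue of Nikishin's factorization theorem \cite{Ni}, and we prove it in the appendix by a variational argument with determinants. For $m$ close to $n$ we also use an idea of Friedland and Gu\'edon \cite{FG}: append a multiple of the identity to a map which behaves well on sparse vectors.

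\section{Preliminaries}

All spaces and maps are complex. We fix $0<p<2$ and put $\theta=p/2<1$. Unless stated otherwise, $c,C$ are positive constants depending only on $p$.

\subsection{Singular values and symmetric spaces}
We write $s_1(x)\ge s_2(x)\ge\cdots$ for the singular values of a matrix, and $\|x\|_u=(\sum_i s_i(x)^u)^{1/u}$. Thus $S_u^n=(\M_n,\|\cdot\|_u)$. Let $\tau=\frac1m\Tr$ on $\M_m$, and for $y\in\M_m$ put
$$d(s;y)=\tau(\chi_{(s,\infty)}(|y|)),\qquad \mu(t;y)=\inf\{s\ge0:d(s;y)\le t\}.$$
For a symmetric function space $E$ on $(0,1)$, the space $E(\M_m)$ is $\M_m$ with $\|y\|_E=\|\mu(y)\|_E$. In particular, $\|y\|_{L_u}=m^{-1/u}\|y\|_u$. We use the following standard facts \cite{FK}:
\begin{gather*}
\mu(s+t;y+z)\le\mu(s;y)+\mu(t;z),\qquad \mu(s+t;yz)\le\mu(s;y)\mu(t;z),\\
\|\mu(y)-\mu(z)\|_{L_1}\le\|y-z\|_{L_1},\qquad |d(s;y)-d(s;z)|\le\tfrac1m\rank(y-z).
\end{gather*}
Also, $\|\cdot\|_{L_\theta}^\theta$ is subadditive, and the Clarkson--McCarthy inequality \cite{Mc} reads
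\begin{equation}\label{clarkson}
\tfrac12\big(\|x+h\|_p^p+\|x-h\|_p^p\big)\le\|x\|_p^p+\|h\|_p^p .
\end{equation}

We compare nonnegative functions on $(0,1)$ in the metric
$$\rho(f,g)=\int_0^1|f^\theta-g^\theta|\,dt\le\|f-g\|_{L_1}^\theta .$$
The next inequality is known \cite{Au}. We include a short proof.

\begin{lem}\label{mirsky}
For $y,z\in\M_m$ we have $\rho(\mu(y),\mu(z))\le\|y-z\|_{L_\theta}^\theta$.
\end{lem}
\begin{proof}
By the singular value decomposition of $y-z$ and the triangle inequality for $\rho$, we may assume that $y-z$ has rank one. Let $a$ be its norm, and put $h(s)=m|d(s;y)-d(s;z)|$. Then $0\le h\le1$ and $\int h=m\|\mu(y)-\mu(z)\|_{L_1}\le a$. Since $s^{\theta-1}$ decreases,
$$m\rho(\mu(y),\mu(z))=\int_0^\infty h(s)\theta s^{\theta-1}ds\le a^\theta.\qedhere$$
\end{proof}

\subsection{Nets}
Let $\Sigma_u(R)=\{x\in\M_n:\rank x\le R,\ \|x\|_u=1\}$. The following covering estimate is standard (cf. \cite{CP}).

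\begin{lem}\label{net}
Let $0<u\le2$ and $0<\alpha<1$. There is a set $\mathcal F\subset\Sigma_u(R)$ with $|\mathcal F|\le e^{C(u,\alpha)nR}$ such that every $x\in\Sigma_u(R)$ is of the form $x_0+x_1+x_2$, where $x_0\in\mathcal F$ and $\rank x_i\le R$, $\|x_i\|_u\le\alpha$ for $i=1,2$.
\end{lem}
\begin{proof}
We may assume $R\le n$. Write $x=U\operatorname{diag}(s)V^*$, where $U,V$ are $n\times R$ isometries and $s$ is a unit vector of $\ell_u^R$. Take sufficiently fine maximal separated sets of isometries, in the operator norm, and of unit vectors, in $\ell_u^R$. Comparison of volumes bounds their cardinalities by $e^{C(u,\alpha)nR}$. The corresponding products give $x_0$ with $\|x-x_0\|_u\le\alpha$. Since $\rank(x-x_0)\le2R$, it remains to split the singular value decomposition of $x-x_0$ in two.
\end{proof}

\subsection{Gaussian matrices}
Given an integer $k$, a vector or matrix is called \emph{Gaussian} if its entries are independent rotation invariant complex Gaussian variables of variance $1/k$. We need two facts, see \cite{DS}. First, if $F$ is an $\ell$-Lipschitz real function of a Gaussian vector and $\PP(F\le a)\ge\frac12$, then
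\begin{equation}\label{gauss}
\PP(F>a+t)\le e^{-kt^2/\ell^2},\qquad t>0.
\end{equation}
Second, a Gaussian $m\times n$ matrix $G$ with $n\le m$ satisfies $\PP(\|G\|_\infty>4\sqrt{m/k})\le e^{-m}$. If $m=n=k$, then $\E\|G\|_\infty^4$ is bounded by an absolute constant.

\section{Proof of Theorem \ref{main}(i)}

We work with block diagonal matrices. One block suffices in this section, but the general case is needed in Section \ref{S4}.

Let $m=Nk\ge n$ with $k\ge7$. Let $\cA_{N,k}\subset\M_m$ be the algebra of block diagonal matrices with $N$ blocks of size $k$. Let $\Phi:\M_m\to\cA_{N,k}$ be the map which deletes the other entries. It is contractive for $\|\cdot\|_1$. Put $a_j=(k/j)^{1/p}$. Since $p<2$,
\begin{equation}\label{tail}
\frac1k\sum_{j\ge\gamma k}a_j^2\le C\gamma^{1-2/p}=:\sigma_\gamma^2,\qquad\gamma>0 .
\end{equation}

Let $G_j,H_j$, $1\le j\le k^2$, be independent Gaussian $m\times n$ matrices. Let $\Omega_0$ be the event that all of them have operator norm at most $4\sqrt N$. Then $\PP(\Omega_0)\ge1-2k^2e^{-k}\ge\frac34$.

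For a finitely supported real sequence $\lambda$, put
$$Z(\lambda)=\sum_l\lambda_l\Phi(g_lh_l^*),$$
where $g_l,h_l$ are independent Gaussian vectors in $\mathbb C^m$. A computation of variances gives
\begin{equation}\label{second}
\E\|Z(\lambda)\|_{L_2}^2=\tfrac1k\|\lambda\|_2^2 .
\end{equation}
Suppose that $y_j\in\M_n$ and that $\lambda$ lists the singular values of all the $y_j$. A Gaussian matrix maps orthonormal vectors to independent Gaussian vectors. Hence
\begin{equation}\label{law}
W=\sum_j\Phi(G_jy_jH_j^*)\quad\text{has the same law as } Z(\lambda).
\end{equation}

\begin{lem}\label{conc}
Let $W$ be as in \eqref{law}, and let $\sigma>0$ satisfy $\sum_j\|y_j\|_2^2\le k\sigma^2$. For $f\in L_1(0,1)$ put $F=\|\mu(W)-f\|_{L_1}$. Then
$$\PP\big(\Omega_0\cap\{F>4\E F+t\}\big)\le\exp\Big(-\frac{kmt^2}{32\sigma^2}\Big),\qquad t>0.$$
\end{lem}
\begin{proof}
For two points of $\Omega_0$, H\"older's inequality gives
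$$\|G_jy_jH_j^*-G_j'y_jH_j'^*\|_1\le4\sqrt N\|y_j\|_2\big(\|G_j-G_j'\|_2+\|H_j-H_j'\|_2\big).$$
Sum over $j$, apply the Cauchy--Schwarz inequality and divide by $m$. This shows that $F|_{\Omega_0}$ is Lipschitz with constant $4\sqrt2\,\sigma/\sqrt m$. Extend it to a function $\widetilde F$ on the whole space with the same constant. By Markov's inequality, $\PP(\widetilde F\le4\E F)\ge\frac34-\frac14$. Now apply \eqref{gauss} to $\widetilde F$.
\end{proof}

The next lemma provides the function which replaces the stable distribution.

\begin{lem}\label{profile}
Let $0<\gamma\le1$. Put $\lambda_l^\gamma=a_l$ for $\gamma k<l\le k^2$ and $\lambda_l^\gamma=0$ otherwise. Let $Z=Z(\lambda^\gamma)$ and $\nu(t)=\E\mu(t;Z)$. Then
\begin{equation}\label{nu}
c_0\chi_{(0,c_0]}\le\nu\le C_0w_p,
\end{equation}
where $c_0\in(0,1)$ and $C_0$ depend only on $p$. Moreover,
$$\E\|\mu(Z)-\nu\|_{L_1}\le4\sigma_\gamma m^{-1/4}.$$
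\end{lem}
\begin{proof}
The terms of $Z$ with $l\le tk/2$ have total rank at most $tm/2$. If $Z_t$ is the sum of the other terms, then $\mu(t;Z)\le\mu(t/2;Z_t)\le(2/t)^{1/2}\|Z_t\|_{L_2}$. By \eqref{tail} and \eqref{second}, $\nu(t)\le(2/t)^{1/2}\sigma_{t/2}\le C_0t^{-1/p}$.

Each diagonal block of $Z$ has the form $G\Lambda H^*$, where $\Lambda=\operatorname{diag}(\lambda^\gamma)$ and $G,H$ are independent Gaussian $k\times k^2$ matrices. By the polar decomposition of $\Lambda H^*$, this block equals $G'(H\Lambda^2H^*)^{1/2}$, where $G'$ is a Gaussian $k\times k$ matrix independent of $H$. Let $H'$ consist of the columns $k+1,\dots,2k$ of $H$. Then $H\Lambda^2H^*\ge2^{-2/p}H'H'^*$. Hence $\mu(Z)\ge2^{-1/p}\mu(Y)$, where $Y$ is the direct sum of the $N$ products $G'H'$.

We have $\E\|Y\|_{L_2}^2=1$ and $\E\|Y\|_{L_4}^4\le C$. H\"older's inequality gives $\E\|Y\|_{L_1}\ge c$. Thus the decreasing function $f=\E\mu(Y)$ satisfies $\|f\|_{L_2}\le1$ and
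$$c\le\|f\|_{L_1}\le\sqrt t+f(t),\qquad0<t<1.$$
Taking $t=c^2/4$ proves the lower bound in \eqref{nu}.

Finally, $Z$ is a function of the $2m$ independent sequences $(g_l(i))_l$ and $(h_l(i))_l$, $1\le i\le m$. Changing one of them changes one row or one column of $Z$, so it changes $d(s;Z)$ by at most $1/m$. By the Efron--Stein inequality, $d(s;Z)$ has variance at most $1/m$. Also $\E\, d(s;Z)\le\sigma_\gamma^2/s^2$. With an independent copy $Z'$ of $Z$, Jensen's inequality gives
$$\E\|\mu(Z)-\nu\|_{L_1}\le\int_0^\infty\E|d(s;Z)-d(s;Z')|\,ds\le\int_0^\infty\min\Big\{\sqrt{\frac2m},\frac{2\sigma_\gamma^2}{s^2}\Big\}ds .$$
Splitting the integral at $s=\sigma_\gamma m^{1/4}$ completes the proof.
\end{proof}

We also need a discrete form of the identity $\mu(x\otimes t^{-1/p})=\|x\|_pt^{-1/p}$ used in \cite{HJSZ}.

\begin{lem}\label{count}
Let $R,b\ge1$ be integers and $x\in\Sigma_p(R)$. Let $\lambda$ be the decreasing arrangement of the numbers $s_i(x)a_j$, $i\le R$, $b\le j\le k^2$, completed by zeros. Then $\lambda_l\le a_l$ for all $l$, and $\lambda_l\ge a_{l+Rb}$ whenever $l+Rb\le k^2$.
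\end{lem}
\begin{proof}
We have $s_i(x)a_j\ge(k/t)^{1/p}$ exactly when $j\le ts_i(x)^p$. There are at most $t$ such pairs $(i,j)$, and letting $t\uparrow l$ gives the first claim. If $t\le k^2$, there are at least $\sum_{i\le R}(ts_i(x)^p-b)=t-Rb$ such pairs. Take $t=l+Rb$.
\end{proof}

\begin{prop}\label{uniform}
For every $0<\delta\le1$ there is $K=K(p,\delta)\ge7$ with the following property. If $N,k,R,b$ are positive integers with $Nk\ge n$ and $KRb\le k$, then there are a linear map $T:\M_n\to\cA_{N,k}$ and a decreasing function $\nu$ satisfying \eqref{nu} such that
\begin{enumerate}
\item[(a)] $\rho(\mu(Tx),\nu)\le\delta$ for all $x\in\Sigma_p(R)$;
\item[(b)] $\|Tx\|_{L_1}\le C(k/b)^{1/p-1/2}\|x\|_2$ whenever $\rank x\le k$.
\end{enumerate}
\end{prop}
\begin{proof}
Define
$$Tx=\sum_{j=b}^{k^2}a_j\Phi(G_jxH_j^*).$$
Choose $\gamma$ and $t$ by $32\sqrt\gamma=(2t)^\theta=\delta/4$, and take $\nu$ from Lemma \ref{profile}.

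\textbf{Step 1: a fixed matrix.} Let $x=\sum_is_i(x)u_iv_i^*\in\Sigma_p(R)$, and let $\lambda$ be as in Lemma \ref{count}. Then $Tx$ is the sum of the terms $s_i(x)a_j\Phi(G_ju_i(H_jv_i)^*)$. Let $W$ be obtained by deleting the $\lfloor\gamma k\rfloor$ terms with the largest coefficients.

On $\Omega_0$, the vectors $g=G_ju_i$ and $h=H_jv_i$ have length at most $4\sqrt N$. Split them into $N$ pieces $g^{(r)},h^{(r)}\in\mathbb C^k$. Concavity and the Cauchy--Schwarz inequality give
$$\|\Phi(gh^*)\|_{L_\theta}^\theta=\frac1{Nk}\sum_{r=1}^N\big(|g^{(r)}||h^{(r)}|\big)^\theta\le\frac1k\Big(\frac{|g||h|}N\Big)^\theta\le\frac{16}k .$$
Since $\lambda_l^\theta\le(k/l)^{1/2}$, it follows that
\begin{equation}\label{head}
\|Tx-W\|_{L_\theta}^\theta\le32\sqrt\gamma=\delta/4\quad\text{on }\Omega_0 .
\end{equation}

The matrix $W$ is of the form \eqref{law}, with the sequence $\lambda'_l=\lambda_l\chi_{\{l>\gamma k\}}$, and $\|\lambda'\|_2^2\le k\sigma_\gamma^2$. By Lemma \ref{count},
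$$\frac1k\|\lambda'-\lambda^\gamma\|_2^2\le\frac1k\sum_{\gamma k<l\le k^2}(a_l^2-\lambda_l^2)+\frac1k\sum_{l>k^2}a_l^2\le\frac{Rb}k\gamma^{-2/p}+Ck^{1-2/p}.$$
Put $F=\|\mu(W)-\nu\|_{L_1}$. By \eqref{second} and Lemma \ref{profile},
$$\E F\le\big(K^{-1}\gamma^{-2/p}+CK^{1-2/p}\big)^{1/2}+4\sigma_\gamma K^{-1/4}.$$
So $4\E F\le t$ if $K$ is large. Lemmas \ref{conc} and \ref{mirsky}, together with \eqref{head}, now give
\begin{equation}\label{fixed}
\PP\big(\Omega_0\cap\{\rho(\mu(Tx),\nu)>\delta/2\}\big)\le e^{-c(p,\delta)km}.
\end{equation}

\textbf{Step 2: assertion (a).} Put $M=2C_0^\theta+1$ and choose $\alpha$ by $\alpha^\theta=\delta/(8M)$. Let $\mathcal F\subset\Sigma_p(R)$ be given by Lemma \ref{net}. We have $nR\le km/K$ and $km\ge K^2$. Hence, for large $K$, \eqref{fixed} shows that on $\Omega_0$, outside an event of probability at most $\frac14$,
$$\rho(\mu(Tx_0),\nu)\le\delta/2\quad\text{for all }x_0\in\mathcal F.$$
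Fix such an outcome. By \eqref{nu}, $\|Tx_0\|_{L_\theta}^\theta\le M$ on $\mathcal F$. The finite number $\Gamma=\sup_{x\in\Sigma_p(R)}\|Tx\|_{L_\theta}^\theta$ therefore satisfies $\Gamma\le M+2\alpha^\theta\Gamma$, so $\Gamma\le2M$. If $x=x_0+x_1+x_2$ as in Lemma \ref{net}, then $\|Tx-Tx_0\|_{L_\theta}^\theta\le4M\alpha^\theta=\delta/2$. Lemma \ref{mirsky} gives (a).

\textbf{Step 3: assertion (b).} For $\|x\|_2=1$, apply Lemma \ref{conc} with $W=Tx$, $f=0$ and $\sigma=\sigma_{b/k}$. Here $\E F\le\sigma$ by \eqref{second}. Thus
$$\PP\big(\Omega_0\cap\{\|Tx\|_{L_1}>(4+A)\sigma\}\big)\le e^{-A^2km/32},\qquad A>0.$$
Lemma \ref{net} with $\alpha=\frac14$ gives a net in $\Sigma_2(k)$ with at most $e^{Ckm}$ elements. Take a large absolute constant $A$. On $\Omega_0$, outside an event of probability at most $\frac14$, the bound $(4+A)\sigma$ holds on the whole net. As in Step 2, the supremum over $\Sigma_2(k)$ is then at most $2(4+A)\sigma$. This is (b).

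Since $\PP(\Omega_0)\ge\frac34$, some outcome satisfies both (a) and (b).
\end{proof}

We next correct the largest singular values by means of Proposition \ref{nikishin}. Put $\varphi(s)=\log(1+s^2)$. Differentiation with respect to $s^\theta$ shows that
\begin{equation}\label{phi}
|\varphi(s)-\varphi(s')|\le\tfrac2\theta|s^\theta-s'^\theta|,\qquad s,s'\ge0 .
\end{equation}

\begin{thm}\label{distribution}
There is $C_1=C_1(p)\ge C_0$ with the following property. For every $\delta'>0$ there is $K=K(p,\delta')$ such that, whenever $m\ge Kn$, there are a linear map $\wT:\M_n\to\M_m$ and a decreasing function $\nu$ satisfying \eqref{nu} for which
$$\mu(\wT x)\le C_1w_p\quad\text{and}\quad\rho(\mu(\wT x),\nu)\le\delta'\qquad\text{whenever }\|x\|_p=1 .$$
\end{thm}
\begin{proof}
Apply Proposition \ref{uniform} with $N=b=1$, $k=m$, $R=n$ and a small $\delta$. If $\|x\|_p=r$, then (a), \eqref{nu} and \eqref{phi} give
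$$\tau(\varphi(|Tx|))\le\int_0^\infty\varphi(C_0rt^{-1/p})\,dt+\tfrac2\theta\delta r^\theta\le Cr^p+\tfrac2\theta\delta .$$
Here the integral is a finite multiple of $r^p$ because $p<2$, and we used $r^\theta\le1+r^p$. Apply Proposition \ref{nikishin} with $\kappa=C$ and $\beta^2=2\delta/\theta$. The resulting map $\wT$ satisfies the first estimate. For $\|x\|_p=1$, \eqref{A2} gives
\begin{align*}
\rho(\mu(\wT x),\mu(Tx))&=\int_0^1\mu(Tx)^\theta-\int_0^1\mu(\wT x)^\theta\\
&\le\int_0^{4\beta}\mu(Tx)^\theta+\beta\int_0^1\mu(Tx)^\theta\le\delta+C\sqrt\beta+C\beta .
\end{align*}
Hence $\rho(\mu(\wT x),\nu)\le C\delta^{1/4}$, which is at most $\delta'$ for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $\mathcal K$ be the set of decreasing functions $f$ with $0\le f\le C_1w_p$. By Helly's theorem and dominated convergence, $(\mathcal K,\rho)$ is compact.

Suppose that $f_j\to f$ in $(\mathcal K,\rho)$. Then $f_j\to f$ in measure. For every $a>0$, the decreasing rearrangement of $|f_j-f|$ is therefore at most $a+C_1w_p\chi_{(0,s_j)}$, where $s_j\to0$. Hence $f_j\to f$ in $E$. It follows that $f\mapsto\|f\|_E$ is continuous, and thus uniformly continuous, on $(\mathcal K,\rho)$.

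By \eqref{nu}, $\|\nu\|_E\ge c_0\|\chi_{(0,c_0)}\|_E>0$. So if $\delta'=\delta'(p,E,\varepsilon)$ is small enough, the map of Theorem \ref{distribution} satisfies
$$(1+\varepsilon)^{-1/2}\|\nu\|_E\le\|\wT x\|_E\le(1+\varepsilon)^{1/2}\|\nu\|_E\quad\text{whenever }\|x\|_p=1.\qedhere$$
\end{proof}

\section{Proofs of Theorem \ref{main}(ii) and Theorem \ref{sharp}}\label{S4}

Let $R\le k\le n$ be positive integers and $N=\lceil n/k\rceil$. For $x\in\M_n$ write $x=x'+x''$, where $x'$ consists of the $R$ leading terms of a singular value decomposition. Put
$$\Delta(x)=\|x''\|_p+R^{1/p-1/2}\big(\|x''\|_2+k^{-1/2}\|x''\|_1\big).$$

\begin{lem}\label{sketch}
There are $K_0\ge7$ and $c_1\in(0,1)$, depending only on $p$, with the following property. Suppose that $K_0R\le k$, and that $\Lambda\ge1$ satisfies $\Delta(x)\le\Lambda\|x\|_p$ for all $x$. Then there is a linear map $\wT:\M_n\to\cA_{N,k}$ such that, for all $x$,
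$$\mu(\wT x)\le C\Lambda\|x\|_pw_p,\qquad\|x\|_p\le C\big(\mu(c_1;\wT x)+\Delta(x)\big).$$
Here $\mu$ is computed in $\M_{Nk}$.
\end{lem}
\begin{proof}
Fix $0<\delta<\frac{c_0}2\big(c_0^\theta-(c_0/2)^\theta\big)$, and let $K_0$ be the corresponding constant in Proposition \ref{uniform}. Take $T$ from that proposition with $b=\lfloor k/(K_0R)\rfloor$, so that $k/b\le2K_0R$. By (a) and \eqref{nu},
$$\mu(c_0/2;Tx')\ge\tfrac{c_0}2\|x'\|_p,\qquad\|Tx'\|_{L_\theta}\le C\|x'\|_p .$$
Split the singular value decomposition of $x''$ into consecutive groups $z_1,z_2,\dots$ of $k$ terms. Then $\|z_1\|_2\le\|x''\|_2$ and $\|z_{i+1}\|_2\le k^{-1/2}\|z_i\|_1$. So (b) gives $\|Tx''\|_{L_1}\le C\Delta(x)$, and consequently $\|Tx\|_{L_\theta}\le C\Lambda\|x\|_p$.

Put $\beta=c_0/16$. By \eqref{phi},
$$\tau(\varphi(|Tx|))\le C(\Lambda\|x\|_p)^{p/2}\le\beta^2+C'\Lambda^p\|x\|_p^p,$$
where $C'$ depends only on $p$. Proposition \ref{nikishin} provides $\wT$ satisfying the first estimate. With $c_1=c_0/8$, \eqref{A2} gives
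$$c\|x'\|_p\le\mu(2c_1;\wT x')\le\mu(c_1;\wT x)+\mu(c_1;Tx'')\le\mu(c_1;\wT x)+C\Delta(x).$$
Since $\|x''\|_p\le\Delta(x)$, the second estimate follows.
\end{proof}

We have to store both $x$ and $\wT x$ in a matrix only slightly larger than $x$. Smaller matrices are regarded as upper left corners of larger ones.

\begin{lem}\label{pack}
Let $m\ge n+2k$. There is a linear map $P:\M_n\oplus\cA_{N,k}\to\M_m$ such that $\|P(x,y)\|\asymp\|x\|+\|y\|$ in each of the following spaces:
\begin{enumerate}
\item[(a)] in $E(\M_m)$, with constants depending only on $E$ and $N$;
\item[(b)] in $S_q^m$, $1<q<\infty$, with constants depending only on $q$;
\item[(c)] in $S_1^m$, with constants $O(\log(N+1))$.
\end{enumerate}
\end{lem}
\begin{proof}
Note that $(N+1)k\le m$. View $x\in\M_{Nk}$ as an $N\times N$ matrix of $k\times k$ blocks. Move each block on or above the diagonal one place to the right, and put $y$ on the vacated diagonal. This defines $P(x,y)$.

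The diagonal of $P(x,y)$ is $y$, and its strictly lower triangular part is that of $x$. Its strictly upper triangular part has the same singular values as the remaining part of $x$. So it suffices to bound the block diagonal and block triangular projections. In case (a) the quasi-triangle inequality does this. In cases (b) and (c) the required bounds are classical \cite{GK,KP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Constants in this proof depend on $p$, $E$ and $\eta$. We may assume $\eta\le1$. Replacing $n$ by $\lfloor m/(1+\eta)\rfloor$, we may also assume $m\le3n$. Put $k=\lfloor(m-n)/2\rfloor$ and $R=\lfloor k/K_0\rfloor$. Only finitely many pairs $(n,m)$ have $R=0$, so let $R\ge1$. Then $R\asymp k\asymp n$, the number $N$ is bounded, and
$$\Delta(x)\lesssim n^{1/p}s_{R+1}(x)\lesssim\|x\|_p .$$
Take $\wT$ from Lemma \ref{sketch}, with $\Lambda\asymp1$.

In $\M_m$, the singular value functions of $n^{1/p}x$ and $\wT x$ are both at most a constant multiple of $\|x\|_pw_p$. In the other direction,
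$$\|n^{1/p}x\|_E\ge n^{1/p}s_{R+1}(x)\|\chi_{(0,R/m)}\|_E,\qquad\|\wT x\|_E\ge\mu(c_1;\wT x)\|\chi_{(0,c_1/3)}\|_E,$$
where the quasi-norms on the left are those of $E(\M_m)$ and $\mu$ is as in Lemma \ref{sketch}. That lemma now gives $\|n^{1/p}x\|_E+\|\wT x\|_E\asymp\|x\|_p$. Thus $x\mapsto P(n^{1/p}x,\wT x)$ has bounded distortion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $1\le q<p<2$. Constants in this proof depend on $p$ and $q$.

\textbf{Step 1: the upper estimate.} Since the distortion does not increase with $m$, we may assume $m\le3n$. If $L\ge n/(3K_0)$, use the inclusion map, which has distortion $n^{1/q-1/p}$. Otherwise $L=(m/(m-n))^{q/(2-q)}$, and we put
$$R=\Big\lfloor\frac n{3K_0L}\Big\rfloor\ge1,\qquad k=\Big\lfloor\frac{m-n}2\Big\rfloor .$$
As $q\ge1$, we have $3K_0R\le n/L\le m-n$. Hence $K_0R\le k\le n$. Moreover,
\begin{equation}\label{balance}
(n/R)^{1/q-1/2}\asymp L^{1/q-1/2}\asymp(n/k)^{1/2}.
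\end{equation}
We have $\|x''\|_u\le R^{1/u-1/q}\|x\|_q$ for $u\ge q$, and $\|x''\|_1\le n^{1-1/q}\|x\|_q$. By \eqref{balance}, $k^{-1/2}n^{1-1/q}\asymp R^{1/2-1/q}$. Therefore
$$\Delta(x)\lesssim R^{1/p-1/q}\|x\|_q\lesssim L^{1/q-1/p}\|x\|_p .$$
Apply Lemma \ref{sketch} with $\Lambda\asymp L^{1/q-1/p}$. Since $w_p\in L_q(0,1)$, we obtain
$$\|x\|_p\lesssim R^{1/p-1/q}\|x\|_q+(Nk)^{-1/q}\|\wT x\|_q\lesssim L^{1/q-1/p}\|x\|_p .$$
By Lemma \ref{pack}, the map $x\mapsto P\big(R^{1/p-1/q}x,(Nk)^{-1/q}\wT x\big)$ has the required distortion. For $q=1$ we also use that $N\asymp L$.

\textbf{Step 2: the lower estimate.} Let $X\subset L_q(\M_m)$ be the range of an embedding of $S_p^n$ with distortion $D$. Let $Q$ be the orthogonal projection of $L_2(\M_m)$ onto $X^\perp$. Put $\ell=\lfloor L\rfloor$ and $\eta=1-n^2/m^2$. Then
$$\sqrt\eta\le\sqrt{2(m-n)/m}\le\sqrt2\,\ell^{1/2-1/q}.$$
If $\eta>\frac1{16}$, then $L$ is bounded and there is nothing to prove. So let $\eta\le\frac1{16}$.

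Choose mutually orthogonal projections $e_1,\dots,e_\ell$ of rank $\lfloor m/\ell\rfloor$. Put $y_i=Ue_iV$, where $U,V$ are unitaries. The action of $U(m)\times U(m)$ on $\M_m$ is irreducible. Hence the average of $\|Qy_i\|_{L_2}^2$ over $U,V$ equals $\eta\tau(e_i)$, and we can fix $U,V$ with $\sum_i\|Qy_i\|_{L_2}^2\le\eta$.

Let $z_i=y_i-Qy_i\in X$, and let $\epsilon_i$ be independent random signs. Since $\sum_i\tau(e_i)\ge\frac12$,
$$\E\Big\|\sum_i\epsilon_iz_i\Big\|_{L_q}\ge\frac12-\sqrt\eta\ge\frac14 .$$
On the other hand,
$$\Big(\sum_i\|z_i\|_{L_q}^p\Big)^{1/p}\le\ell^{1/p-1/q}+\ell^{1/p-1/2}\sqrt\eta\le3\ell^{1/p-1/q}.$$
By \eqref{clarkson}, $S_p^n$ has type $p$ with constant $1$. So $X$ has type $p$ with constant $D$, and $D\ge\frac1{12}\ell^{1/q-1/p}$.
\end{proof}

\begin{rem}
By duality, Theorem \ref{main}(i) shows that for $2<u<v\le\infty$ the space $S_u^n$ is $(1+\varepsilon)$-isomorphic to a quotient of $S_v^m$ whenever $m\ge K(u,v,\varepsilon)n$.
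\end{rem}

\begin{rem}
For $1\le q<p<2$, even the diagonal of $S_p^n$ needs matrices of size proportional to $n$. The case $q=p$ is due to Schechtman \cite{Sch}. Suppose that $y_1,\dots,y_n\in\M_m$ satisfy $\|\xi\|_p\le\|\sum\xi_iy_i\|_q\le D\|\xi\|_p$ for all $\xi\in\mathbb C^n$. By the noncommutative Khintchine inequality \cite{LP}, the norm $\E\|\sum\epsilon_iy_i\|_q$ on $n$-tuples is equivalent to the dual of the norm
$$\max\Big\{\Big\|\Big(\sum z_i^*z_i\Big)^{1/2}\Big\|_{q'},\Big\|\Big(\sum z_iz_i^*\Big)^{1/2}\Big\|_{q'}\Big\},\qquad\tfrac1q+\tfrac1{q'}=1.$$
So there is a tuple $(z_i)$ of norm one with $\Tr(z_iy_i)\ge0$ and $\sum\Tr(z_iy_i)\gtrsim n^{1/p}$. Consider the positive matrices $B_i=z_i^*z_i\oplus z_iz_i^*\oplus\Tr(z_iy_i)\oplus1$ of size $2m+2$. By \cite{SHS} there are $t_i\ge0$, only $O(m)$ of them nonzero, with $\sum B_i\le\sum t_i^2B_i\le2\sum B_i$. Pairing $(t_iz_i)$ with $(t_iy_i)$ gives
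$$n^{1/p}\lesssim D\|(t_i)\|_p\lesssim Dm^{1/p-1/2}n^{1/2}.$$
Hence $n\lesssim D^{2p/(2-p)}m$.
\end{rem}

\begin{rem}
We do not know whether the logarithmic factor in Theorem \ref{sharp} is needed for $q=1$. For $q<1$ we have not determined the rate at which the distortion grows as $m/n\to1$.
\end{rem}

\appendix
\section{A two-sided change of density}

\begin{lem}\label{det}
Let $Y,y\in\M_m$, $A=(1+YY^*)^{-1/2}$ and $B=(1+Y^*Y)^{-1/2}$. If $z$ is uniformly distributed on the unit circle, then
$$\E\,\tau\log(1+|Y+zy|^2)\ge\tau\log(1+|Y|^2)+2\tau\log^+|AyB| .$$
\end{lem}
\begin{proof}
Put $F=1+zBY^*yB$ and $Q=AyB$. We have
$$\begin{pmatrix}B&BY^*\\-AY&A\end{pmatrix}\begin{pmatrix}1\\Y+zy\end{pmatrix}B=\begin{pmatrix}F\\zQ\end{pmatrix},$$
and the first matrix on the left is unitary. Hence $B(1+|Y+zy|^2)B=F^*F+|Q|^2$.

Let $\pi=\chi_{(1,\infty)}(|Q|)$ and $M=(1-\pi)F+\pi|Q|$. Then
$$M^*M=F^*(1-\pi)F+\pi|Q|^2\le F^*F+|Q|^2 .$$
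Since $\pi M(1-\pi)=0$, the matrix $M$ is block triangular. Therefore
$$\log|\det M|=\Tr\log^+|Q|+\log|f(z)|,$$
where $f(z)$ is the determinant of the compression of $F$ to the range of $1-\pi$. This is a polynomial with $f(0)=1$, so $\E\log|f(z)|\ge0$ by Jensen's formula. It follows that
$$\E\log\det(1+|Y+zy|^2)-\log\det(1+|Y|^2)\ge2\Tr\log^+|Q|.$$
Divide by $m$.
\end{proof}

\begin{prop}\label{nikishin}
Let $\cA\subset\M_m$ be a unital $*$-subalgebra and $\kappa,\beta>0$. Let $T:\M_n\to\cA$ be a linear map such that
$$\tau\log(1+|Tx|^2)\le\kappa\|x\|_p^p+\beta^2,\qquad x\in\M_n .$$
Then there are positive contractions $A,B\in\cA$ such that $\wT x=A(Tx)B$ satisfies, for all $x\in\M_n$ and $t>0$,
\begin{gather}
\mu(t;\wT x)\le e(\kappa/t)^{1/p}\|x\|_p,\label{A1}\\
e^{-\beta}\mu(t+4\beta;Tx)\le\mu(t;\wT x)\le\mu(t;Tx).\label{A2}
\end{gather}
\end{prop}
\begin{proof}
The continuous function
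$$\Psi(x)=\tau\log(1+|Tx|^2)-2\kappa\|x\|_p^p$$
is at most $\beta^2-\kappa\|x\|_p^p$. So it attains its maximum at some point $x_0$. Put $Y=Tx_0$, and define $A,B$ as in Lemma \ref{det}. From $\Psi(x_0)\ge\Psi(0)=0$ we get $\kappa\|x_0\|_p^p\le\beta^2$. Hence
\begin{equation}\label{small}
\tau\log(1+|Y|^2)\le2\beta^2 .
\end{equation}

For every $x$ we have $\E\Psi(x_0+zx)\le\Psi(x_0)$. By \eqref{clarkson}, $\E\|x_0+zx\|_p^p\le\|x_0\|_p^p+\|x\|_p^p$. Together with Lemma \ref{det}, this gives
$$d(e;\wT x)\le\tau\log^+|\wT x|\le\kappa\|x\|_p^p .$$
Rescaling $x$ so that $\kappa\|x\|_p^p=t$ proves \eqref{A1}.

By \eqref{small} and Markov's inequality, $\mu(2\beta;A^{-1})=\mu(2\beta;B^{-1})\le e^{\beta/2}$. Since $Tx=A^{-1}(\wT x)B^{-1}$, the first inequality in \eqref{A2} follows. The second holds because $A$ and $B$ are contractions.
\end{proof}

\end{document}
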